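\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\sig}{\operatorname{sig}}

\title{On-Line Multiplication on Turing Machines in Nearly Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two integers whose bits arrive in pairs, least significant first, the \emph{on-line multiplication problem} is to write each bit of the product before reading the next pair. In 1974, Paterson, Fischer, and Meyer proved that a multitape Turing machine needs $\Omega(n\log n)$ steps for the first $n$ bits. It has been open since then how closely this bound can be approached. The best published upper bound, due to van der Hoeven, exceeds it by a factor $2^{O(\sqrt{\log\log n})}$.

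We give a deterministic multitape Turing machine that uses $n\log n\cdot 2^{O(\log^* n)}$ steps. This determines the bit complexity of on-line multiplication up to a factor $2^{O(\log^* n)}$, which we do not remove. For power series over any field we also prove that on-line programs need $\Omega(n\log n)$ nonscalar multiplications. Over infinite fields this is tight, while $2n-1$ suffice off-line. Our data structure resembles the log-structured hierarchy that Bille et al.\ used to index a sliding window. It stores approximate Fourier transforms in place of suffix trees, and merges them at a cost per bit that is nearly independent of their length.
\end{abstract}

\section{Introduction}
The \emph{on-line multiplication problem} is to compute the product of two integers $x$ and $y$ that are presented as streams of bits, starting from the least significant end. Bit $t$ of the product depends only on bits $0,\ldots,t$ of the factors, and it must be written before any later bit is read. In this paper we study the problem in its original model, the multitape Turing machine, which is also the standard model for the bit complexity of arithmetic.

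The on-line restriction arises whenever the output of a multiplication feeds back into its input. This happens when power series or $p$-adic numbers are computed from recursive equations, and in that setting the problem is called \emph{relaxed multiplication}~\cite{vdH2002,BHL2011}. It is also one of the few natural arithmetic problems with an unconditional superlinear lower bound.

The first such bound, $\Omega(n\log n/(\log\log n)^2)$, is due to Cook and Aanderaa~\cite{CA1969}. Paterson, Fischer, and Meyer~\cite{PFM1974} raised it to $\Omega(n\log n)$ for multitape Turing machines. In the other direction, Fischer and Stockmeyer~\cite{FS1974} turned any off-line algorithm with running time $M(n)$ into an on-line algorithm with running time $O(M(n)\log n)$. Van der Hoeven~\cite{vdH2007} reduced the overhead by reusing Fourier transforms. For power series over fields with enough roots of unity, he obtained $O(n\log n\cdot e^{2\sqrt{\ln 2\,\ln\ln n}})$ operations. He later extended the method to other rings and to $p$-adic numbers~\cite{vdH2014}. For integers this gives a bound of the form $n\log n\cdot 2^{O(\sqrt{\log\log n})}$, the best that we know of.

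The off-line problem has advanced further. F\"urer~\cite{Furer2009} obtained $M(n)=n\log n\cdot 2^{O(\log^* n)}$, and Harvey and van der Hoeven~\cite{HvdH2021} obtained $O(n\log n)$. A recent preprint~\cite{OpenAImult} gives $O(n\log^{\alpha}n)$ for a constant $\alpha<1$, and the exponent $1/2+o(1)$ has since been reported (see~\cite[Section~3]{Primes2026}). Even with that exponent, the reduction of Fischer and Stockmeyer gives only $n\log^{3/2+o(1)}n$. Van der Hoeven's recursion can be retuned to profit from such algorithms, as we do over $\mathbb{C}$ in Section~\ref{sec:algebraic}, but a power of $\log\log n$ remains. The on-line problem has also been studied in the cell-probe model, where Clifford and Jalsenius~\cite{CJ2011} proved tight bounds. Upper bounds in models with random access do not carry over to our setting, since a Turing machine has neither word operations nor table lookup, and pays for every cell that a head crosses.

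We reduce the gap to the lower bound of Paterson, Fischer, and Meyer to a factor $2^{O(\log^* n)}$. The only off-line multiplication algorithm that we need for this is the one in~\cite{HvdH2021}.

Our data structure resembles the sliding window string index of Bille, Fischer, G{\o}rtz, Pedersen, and Stordalen~\cite{BFGPS2023}, which builds on log-structured merging~\cite{OCGO1996} (see also~\cite{BS1980}). They cover a stream by segments of exponentially growing sizes, keep a static structure for each segment, and merge the structures as in a binary counter. Each character then costs the number of levels times the merging cost per character. Their structures are suffix trees, for which the second factor is constant. The natural structure for multiplication is the Fourier transform, which is too expensive to recompute on every level. We show that approximate transforms can be merged cheaply, and that the resulting hierarchy can be nested inside itself and laid out on a fixed number of tapes.

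\subsection{Setup and Results}
Let $x=\sum_t x_t2^t$ and $y=\sum_t y_t2^t$ with $x_t,y_t\in\{0,1\}$. An \emph{on-line multiplier} is a deterministic Turing machine with a finite alphabet, a fixed number of one-dimensional work tapes, and one-way input and output tapes. For $t=0,1,2,\ldots$ it
\begin{itemize}
\item reads the pair $(x_t,y_t)$, and then
\item writes bit $t$ of $xy$ before it reads the next pair.
\end{itemize}
The machine is not told the length of the input. Logarithms are binary, and $\log^* n$ is the number of times that $\log$ must be applied to $n$ to reach a value of at most $1$.

\begin{theorem}\label{thm:main}
There is an on-line multiplier that, for every $n\geq 2$, writes the first $n$ bits of the product within $n\log n\cdot 2^{O(\log^* n)}$ steps.
\end{theorem}

Every on-line multiplier needs $\Omega(n\log n)$ steps~\cite{PFM1974}. Thus Theorem~\ref{thm:main} is optimal up to a factor that grows more slowly than any fixed iterate of the logarithm.

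We also consider power series. An \emph{on-line program of order $n$} over a field is a straight-line program with constants and the operations $+,-,\times$, divided into stages $0,\ldots,n-1$. Stage $t$ may use all earlier results and the indeterminates $f_s,g_s$ with $s\leq t$. It must compute the polynomial $h_t=\sum_{s\leq t}f_sg_{t-s}$. A multiplication is \emph{nonscalar} if neither operand is a constant.

\begin{theorem}\label{thm:algebraic}
Let $n\geq 4$ be a power of two.
\begin{enumerate}[label=(\alph*)]
\item Over any field, an on-line program of order $n$ has at least $\frac14 n\log n$ nonscalar multiplications.
\item Suppose that for a constant $0<\alpha<1$ the discrete Fourier transform of each length $N=2^j$ has a straight-line program of size $O(N\log^\alpha N)$ over $\mathbb{C}$. Then there is an on-line program of order $n$ over $\mathbb{C}$ of size $O(n\log n\,(\log\log n)^{c})$, where $c$ depends only on $\alpha$.
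\end{enumerate}
\end{theorem}

Over an infinite field, evaluation and interpolation multiply off-line with $2n-1$ nonscalar multiplications, and hence on-line with $O(n\log n)$ by the reduction in~\cite{FS1974}. So in this measure the logarithmic overhead of that reduction is necessary. A transform as in (b), with $\alpha=1-10^{-13}$, is announced in~\cite{OpenAIdft}.

\subsection{Techniques}
We group the bits into digits of $b\approx\log n$ bits and convolve the two digit streams. Level $i$ of our structure cuts the streams into segments of length $k^i$, where $k=2^\kappa$ and $\kappa\approx\log^3b$. It is responsible for the pairs of digits whose smaller index lies between $k^i$ and $k^{i+1}$. Once the segments are Fourier transformed, this task splits into one on-line convolution with a window of length $k$ for each frequency. The division of the pairs by scale is from Fischer and Stockmeyer~\cite{FS1974}, and the recursion on each frequency is from van der Hoeven~\cite{vdH2007}.

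Each round of this recursion enlarges the data by a constant factor, so we want few rounds, and hence a small $k$. But there are about $b/\kappa$ levels, so a level can afford only $O(\kappa)$ steps per bit. This is far too little to transform a long segment from scratch. We therefore compute the transform of a segment from those of its $k$ children. If the transforms are oversampled, a value at a new frequency is determined to $\Theta(b)$ bits by $O(b)$ neighboring values. A merge then consists of transforms of length $O(k)$ and filters of length $O(b)$, however long the segments are. Results travel down the hierarchy by the adjoint map and never leave the frequency domain. Interpolating oversampled transforms is a familiar numerical tool~\cite{DR1993}, and our two passes are modeled on the multilevel fast multipole method~\cite{SC1995}. We show that $O(b)$ bits of precision suffice through all levels to recover the exact answer.

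By Chinese remaindering, the short convolutions become instances of the original problem with $\kappa$-bit digits. Thus $b$ drops to about $\log^3 b$ in each round, and as in F\"urer's algorithm there are $O(\log^* n)$ rounds.

Finally, a very large number of recursive instances are in progress at once, and the machine cannot afford to scan their states whenever they receive an input. We divide every state into layers of doubling sizes, where layer $h$ is needed only once every $2^h$ steps. This is a binary counter, like that of~\cite{BFGPS2023}, used as a memory layout, and it resembles the tape simulation of Hennie and Stearns~\cite{HS1966}. We show that the recursion preserves this form.

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation and lists the subroutines that we use. Section~\ref{sec:merge} shows how to merge and split transforms. Section~\ref{sec:band} builds the hierarchy, and Section~\ref{sec:mult} derives Theorem~\ref{thm:main} from it. Section~\ref{sec:algebraic} proves Theorem~\ref{thm:algebraic}.

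\section{Preliminaries}\label{sec:prelim}
Sequences and vectors are indexed from $0$. For a given length $N$, \emph{segment} $v$ of a sequence consists of its entries $vN,\ldots,(v+1)N-1$. We write $F*G$ for convolution, $\Phi^*$ for the conjugate transpose of a matrix $\Phi$, and $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$.

The \emph{spectrum} $\widehat F\in\mathbb{C}^{4N}$ of a vector $F\in\mathbb{C}^N$ and the \emph{signal} $\sig(Y)\in\mathbb{C}^N$ of a vector $Y\in\mathbb{C}^{4N}$ are given by
\[
\widehat F[m]=\sum_{j<N}F[j]\,e\Big(\frac{mj}{4N}\Big),\qquad
\sig(Y)[j]=\sum_{m<4N}Y[m]\,e\Big({-}\frac{mj}{4N}\Big).
\]
Both maps are linear, and $\|\sig(Y)\|_\infty\leq\|Y\|_1$. We represent an input segment by its spectrum. We represent an output segment by any vector that has it as its signal.

We compute with complex fixed-point numbers. For a precision $p$ we put $\epsilon=2^{-p}$. To \emph{round} a number is to replace its real and imaginary parts by nearest multiples of $\epsilon$, which moves it by at most $\epsilon$. We use the following results for multitape Turing machines.
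\begin{enumerate}[label=(F\arabic*)]
\item Two $m$-bit integers can be multiplied in $O(m\log m)$ time~\cite{HvdH2021}. Hence, by Kronecker substitution, two sequences of $O(h)$ fixed-point numbers of $O(p)$ bits can be convolved exactly in $O(hp\log(hp))$ time, provided that $\log h=O(p)$.
\item An $h\times h'$ array with $O(p)$-bit entries can be transposed in $O(hh'p\log(2\min(h,h')))$ time~\cite{BGS2007}.
\item Let distinct primes be given whose product $Q$ has $O(p)$ bits, together with the inverse of $Q/\pi$ modulo each of these primes $\pi$. In $O(p\log^2p)$ time we can reduce an $O(p)$-bit integer modulo all of the primes, or recover an integer of absolute value below $Q/2$ from its residues. This is the product tree method~\cite[Section~10.3]{GG2013} combined with (F1).
\end{enumerate}
Lists are written with brackets and separators. As usual, subroutines and recursion are implemented by using the tapes as stacks. The overhead of a call is then linear in the length of its arguments and results.

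\section{Merging and Splitting Spectra}\label{sec:merge}
Here we construct a linear map that approximately takes the spectra of $k$ adjacent segments to the spectrum of their concatenation. Throughout the section, $N$ and $k=2^\kappa$ are powers of two, $p\geq24$, and $\log p\leq\kappa\leq p$. We set $q=2p$ and $\Lambda=2q^2+1$.

\subsection{Interpolation}
Let $D=\{-q+1,\ldots,q\}$. For $d\in D$, let $\ell_d(\xi)=\prod_{d'\in D\setminus\{d\}}(\xi-d')/(d-d')$ be the Lagrange polynomial of the node $d$.

\begin{lemma}\label{lem:interp}
Let $0\leq\xi\leq1$ and $0\leq\theta\leq1/4$. Then $|\ell_d(\xi)|\leq q$ for all $d\in D$, and
\[
\Big|e(\theta\xi)-\sum_{d\in D}\ell_d(\xi)e(\theta d)\Big|\leq\epsilon .
\]
\end{lemma}
\begin{proof}
We have $|\xi-d|\leq d$ for $d\geq1$ and $|\xi-d|\leq1-d$ for $d\leq0$. So the product of $|\xi-d|$ over any subset of $D$ is at most $(q!)^2$. The denominator of $\ell_d$ has absolute value $(q-1+d)!\,(q-d)!\geq q!\,(q-1)!$, which proves the first claim.

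The derivatives of order $2q$ of $\cos(2\pi\theta\xi)$ and $\sin(2\pi\theta\xi)$ are bounded by $(\pi/2)^{2q}$. Apply the Lagrange remainder formula to both functions. Since $\binom{2q}{q}\geq4^q/(2q+1)$ and $(\pi/4)^3<1/2$, the error is at most
\[
2\Big(\frac\pi2\Big)^{2q}\frac{(q!)^2}{(2q)!}\leq2(2q+1)\Big(\frac\pi4\Big)^{2q}\leq2(4p+1)2^{-4p/3}.
\]
This is at most $2^{-p}$ for $p\geq24$.
\end{proof}

\subsection{The Merge Matrices}
Let $\gamma_h=e(h^2/8k)$. Following Bluestein~\cite{Bluestein1970}, we use the identity $e(ru/4k)=\gamma_r\gamma_u\overline{\gamma_{r-u}}$. Fix $O(p)$-bit approximations $\tilde\gamma_h$ for $|h|<4k$ and $\tilde\ell_d(\rho/k)$ for $d\in D$ and $0\leq\rho<k$, each within $\epsilon^2$ of the true value.

For a frequency $0\leq a<4kN$, write $r=a\bmod4k$ and $\rho=a\bmod k$. For $0\leq u<k$ we define the $4kN\times4N$ matrix $\Phi_u$ by
\begin{equation}\label{eq:phi}
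(\Phi_uX)[a]=\tilde\gamma_r\tilde\gamma_u\overline{\tilde\gamma_{r-u}}\,\sum_{d\in D}\tilde\ell_d(\rho/k)\,X\big[(\lfloor a/k\rfloor+d)\bmod4N\big].
\end{equation}
To \emph{merge} vectors $X_0,\ldots,X_{k-1}\in\mathbb{C}^{4N}$ is to compute $\sum_u\Phi_uX_u$. To \emph{split} a vector $Y\in\mathbb{C}^{4kN}$ is to compute $\Phi_0^*Y,\ldots,\Phi_{k-1}^*Y$.

\begin{lemma}\label{lem:accuracy}
The matrices $\Phi_u$ have the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\|\Phi_uX\|_\infty\leq\Lambda\|X\|_\infty$ and $\|\Phi_u^*Y\|_1\leq\Lambda\|Y\|_1$.
\item If $F$ is the concatenation of $F_0,\ldots,F_{k-1}\in\mathbb{C}^N$, then $\|\widehat F-\sum_u\Phi_u\widehat{F_u}\|_\infty\leq2\epsilon\|F\|_1$.
\item For $0\leq j<N$ we have $|\sig(\Phi_u^*Y)[j]-\sig(Y)[uN+j]|\leq2\epsilon\|Y\|_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
With exact constants, the coefficient of the term $d$ in~\eqref{eq:phi} would be $e(au/4k)\ell_d(\rho/k)$, which has absolute value at most $q$. The approximations change it by at most $(q+\epsilon^2)(1+\epsilon^2)^3-q\leq8q\epsilon^2$. Over the $2q$ terms the changes add up to at most $16q^2\epsilon^2\leq\epsilon$. So the absolute values in each row of $\Phi_u$ sum to at most $\Lambda$, which gives both parts of (a).

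Let $0\leq j<N$. With exact constants, applying row $a$ of $\Phi_u$ to the vector $(e(mj/4N))_m$ gives
\[
e\Big(\frac{au}{4k}\Big)\,e\Big(\frac{\lfloor a/k\rfloor j}{4N}\Big)\sum_{d\in D}\ell_d(\rho/k)\,e\Big(\frac{dj}{4N}\Big).
\]
We use Lemma~\ref{lem:interp} with $\theta=j/4N$ and $\xi=\rho/k$, and add the error $\epsilon$ from the constants. Since $\lfloor a/k\rfloor+\rho/k=a/k$, we get
\begin{equation}\label{eq:wave}
\Big|\sum_m\Phi_u[a,m]\,e\Big(\frac{mj}{4N}\Big)-e\Big(\frac{a(uN+j)}{4kN}\Big)\Big|\leq2\epsilon .
\end{equation}
For (b), multiply the difference in~\eqref{eq:wave} by $F_u[j]$ and sum over $u$ and $j$. For (c), conjugate it, multiply by $Y[a]$, and sum over $a$.
\end{proof}

\begin{lemma}\label{lem:mergetime}
Vectors of $O(p)$-bit fixed-point numbers can be merged and split exactly in $O(kNp\kappa)$ time, given a table of $O(kNp)$ bits. The table depends only on $k$, $N$, and $p$, and can be computed in $2^{O(\kappa)}$ time.
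\end{lemma}
\begin{proof}
To merge, we first compute
\[
A_r[m]=\tilde\gamma_r\sum_{u<k}\overline{\tilde\gamma_{r-u}}\,\big(\tilde\gamma_uX_u[m]\big)\qquad(0\leq r<4k,\ 0\leq m<4N).
\]
For each $m$ this takes $O(k)$ multiplications and one convolution of length $O(k)$. By (F1) the time for each $m$ is $O(kp\log(kp))=O(kp\kappa)$.

Entry $a=4k\mu+r$ of the result is $\sum_d\tilde\ell_d(\rho/k)A_r[(4\mu+\lfloor r/k\rfloor+d)\bmod4N]$, where $\rho=r\bmod k$. For fixed $r$ these are every fourth entry of the cyclic convolution of $A_r$ with a fixed filter. We add up in advance the coefficients whose indices $d$ agree modulo $4N$, so that the filter has length $h=\min(2q,4N)$. Cutting $A_r$ into chunks of length $h$ leaves $O(N/h)$ convolutions of length $h$. By (F1) the time for each $r$ is $O(Np\log p)$.

Before, between, and after the two phases we transpose an array with $O(kN)$ entries and one side of length at most $4k$. By (F2) this takes $O(kNp\kappa)$ time. Every intermediate value is a sum of $2^{O(p)}$ products of a constant number of $O(p)$-bit numbers, so it has $O(p)$ bits.

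To split, we apply the adjoints of these operations in reverse order. They are again multiplications by constants, convolutions of the same lengths, and transpositions, with insertion of zeros in place of the selection of entries. The table holds the $O(k)$ numbers $\tilde\gamma_h$ and the $k$ filters of length $\min(2q,4N)$. It can be computed in time polynomial in $k$ and $p$, and $p\leq k$.
\end{proof}

\section{The Band Product Problem}\label{sec:band}
Let $K=2^J$ with $1\leq J\leq b$, and let $f_0,f_1,\ldots$ and $g_0,g_1,\ldots$ be streams of integers in $[0,2^b)$. Their \emph{band product} is the sequence
\[
z_t=\sum_{\substack{s+s'=t\\1\leq\min(s,s')<K}}f_s\,g_{s'} .
\]
The sum has fewer than $2K$ terms, and all of its indices are smaller than $t$. In the \emph{$(K,b)$-band product problem}, update $t=1,2,\ldots$ receives $f_{t-1}$ and $g_{t-1}$ and must return $z_t$.

Let $\nu(t)$ be the largest $h<J$ such that $2^h$ divides $t$. A solution is \emph{layered} if its state consists of strings $L_0,\ldots,L_{J-1}$, and update $t$ is a call to a Turing machine subroutine that receives only $f_{t-1}$, $g_{t-1}$, and $L_0,\ldots,L_{\nu(t)}$. The subroutine returns $z_t$ and the new contents of these layers. The solution has \emph{width} $W$ if $|L_h|\leq W2^h$ at all times. A \emph{period} is a sequence of updates $aK+1,\ldots,(a+1)K$ for an integer $a\geq0$, and the solution has \emph{cost} $T$ if every period takes at most $TK$ time. Over a period,
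\begin{equation}\label{eq:ruler}
\sum_t2^{\nu(t)}\leq JK\leq bK,
\end{equation}
since $\nu(t)=h$ for at most $K/2^h$ of the updates.

We construct a layered solution by recursion on $b$. For $b$ below a constant $b_0$, we keep the first $K$ input pairs, the last $K$ input pairs, and $\min(t,2K)$ in $L_0$, and evaluate the sum directly. This has constant width and cost. For $b\geq b_0$ we set
\[
B=2^b,\quad p=8b,\quad\kappa=\lceil\log^3b\rceil,\quad k=2^\kappa,\quad I=\lceil J/\kappa\rceil,\quad R=\lceil22b/(\kappa-1)\rceil,
\]
so that $\epsilon=B^{-8}$. We choose $b_0$ so large that $B>160$, $\log p\leq\kappa<b$, and
\begin{equation}\label{eq:growth}
(2\Lambda)^I\leq B,
\end{equation}
and so that there are at least $R$ primes between $k/2$ and $k$. Condition~\eqref{eq:growth} holds for large $b$ because $I\leq2b/\kappa$ and $\log(2\Lambda)=O(\log b)$. The primes exist by the prime number theorem. We fix $R$ of them, and note that their product exceeds $B^{22}$.

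\subsection{Data Structure}
There are $I$ \emph{levels}, numbered from $0$. Level $i$ works with segments of length $N_i=k^i$, and we put $k_i=\min(k,K/N_i)\geq2$. For $i>0$, each segment of level $i$ is the \emph{parent} of $k$ segments of level $i-1$. Let $z^{(i)}$ be the part of the band product that comes from the pairs with $N_i\leq\min(s,s')<N_ik_i$. These ranges partition $[1,K)$, so $z=\sum_iz^{(i)}$.

Fix a level $i$, write $N=N_i$, and let $F_u$ and $G_u$ be the segments of $f$ and $g$. Define
\[
C_v=\sum_{\substack{u+u'=v\\1\leq\min(u,u')<k_i}}F_u*G_{u'},\qquad
E_v[m]=\sum_{\substack{u+u'=v\\1\leq\min(u,u')<k_i}}\widehat{F_u}[m]\,\widehat{G_{u'}}[m]\quad(0\leq m<4N).
\]
We regard $C_v$ as a vector of length $2N$. It contributes to $z^{(i)}$ from position $vN$ onwards, and so crosses the boundary between segments $v$ and $v+1$. Thus entry $j$ of segment $v\geq1$ of $z^{(i)}$ is $C_v[j]+C_{v-1}[N+j]$. Fourier inversion gives $C_v[j]=\frac1{4N}\sum_mE_v[m]e(-mj/4N)$ for $0\leq j<2N$. Therefore segment $v$ of $z^{(i)}$ is the signal of the vector with entries
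\begin{equation}\label{eq:boundary}
\frac{E_v[m]+e(-m/4)\,E_{v-1}[m]}{4N}.
\end{equation}
Note that $e(-m/4)$ is a power of $\sqrt{-1}$, that $E_0=0$, and that segment $0$ of $z^{(i)}$ is zero.

Level $i$ stores the following.
\begin{itemize}
\item A set of $16NR$ \emph{channels}, each of which is an instance of the $(k_i,\kappa)$-band product problem. There are $4R$ channels for each frequency $m<4N$.
\item Its most recent approximation $P_v$ of $E_v$. Initially this is $P_0=0$.
\item If $i<I-1$, an \emph{input buffer}. It holds approximate spectra $X_u$ and $X'_u$ of those complete segments $F_u$ and $G_u$ whose parent is not yet complete.
\item If $i<I-1$, an \emph{output buffer}. It holds a vector in $\mathbb{C}^{4N}$, called a \emph{piece}, for each of the remaining segments under the current parent. The piece represents the contribution of all higher levels to that segment. Initially the buffer holds zero vectors for segments $1,\ldots,k-1$.
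\end{itemize}

\subsection{Updates}
Level $i$ is \emph{active} in update $t$ if $N_i$ divides $t$. It then performs its \emph{round} $v=t/N_i$. Its input segments with number $v-1$ have just become complete, and its output segment $v$ is about to begin. We first visit the active levels from the bottom up and do the following on each.
\begin{enumerate}
\item \emph{Obtain $X_{v-1}$ and $X'_{v-1}$.} On level $0$ these consist of four copies of $f_{t-1}$ and of $g_{t-1}$. On a higher level, we take the $k-1$ pairs of spectra out of the input buffer of level $i-1$, together with the pair that level $i-1$ has just obtained. We merge the spectra of each stream and round the results. If level $i+1$ exists and is not active, we append the new pair to the input buffer of level $i$.
\item \emph{Compute, exactly and for every $m<4N$,}
\[
P_v[m]=\sum_{\substack{u+u'=v\\1\leq\min(u,u')<k_i}}X_u[m]\,X'_{u'}[m].
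\]
After we scale the spectra by $1/\epsilon$ and separate real and imaginary parts, this amounts to four band products of integer streams. For each of the four products and each of the $R$ primes, we perform update $v$ of one channel on the residues of the two new integers. We reduce the answers modulo the respective primes and recover the four integers by (F3).
\item \emph{Compute $Z_v$} by rounding the vector with entries $(P_v[m]+e(-m/4)P_{v-1}[m])/4N$.
\end{enumerate}
We then visit the active levels from the top down.
\begin{enumerate}[resume]
\item \emph{Compute $Y_v$.} On level $I-1$ we set $Y_v=Z_v$. On any other level we remove the piece for segment $v$ from the output buffer and add it to $Z_v$.
\item \emph{Pass $Y_v$ down.} If $i>0$, we split $Y_v$ and round the $k$ results. These become the pieces for segments $vk,\ldots,vk+k-1$ of level $i-1$. If $i=0$, we return the integer nearest to $\sig(Y_v)[0]$.
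\end{enumerate}

\subsection{Correctness}
Each level may amplify errors and magnitudes by a factor $\Lambda$. By~\eqref{eq:growth}, there are few enough levels that this costs only $O(b)$ bits in total.

\begin{lemma}\label{lem:correct}
Update $t$ returns $z_t$, and all entries of the vectors $X_u$, $X'_u$, $P_v$, $Z_v$, $Y_v$, and of the pieces have $O(b)$ bits.
\end{lemma}
\begin{proof}
Recall that $N_i,k_i\leq K\leq B$. We follow the data up through the levels, through the channels, and down again.

\emph{Spectra.} Let $\delta_i$ be the supremum of the errors in the entries of the spectra on level $i$. Then $\delta_0=0$. Lemma~\ref{lem:accuracy}(a,b) and the rounding in step~1 give
\[
\delta_{i+1}\leq k\Lambda\delta_i+2\epsilon N_{i+1}B+\epsilon .
\]
By induction, $\delta_i\leq3\epsilon BN_i(2\Lambda)^i\leq3\epsilon B^3$. The entries of the exact spectra are at most $B^2$ in absolute value, so those of the stored spectra are at most $2B^2$.

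\emph{Channels.} The integers entering step~2 are at most $2B^{10}$ in absolute value, and their band products are at most $2B\cdot4B^{20}<B^{22}/2$. The residues lie in $[0,2^\kappa)$ and $k_i\leq2^\kappa$, so the channels are valid instances. By induction on $b$, a channel returns the exact band product of its residues. This is congruent to the desired integer modulo the prime of the channel. Hence step~2 is exact.

Each sum $P_v[m]$ has at most $2B$ terms. Therefore
\[
|P_v[m]|\leq8B^5,\qquad|P_v[m]-E_v[m]|\leq2B\cdot3\epsilon B^3\cdot3B^2=18\epsilon B^6 .
\]
Rounding a vector of length $4N_i$ changes it by at most $4B\epsilon$ in the $1$-norm. It follows that $\|Z_v\|_1\leq17B^5$. By~\eqref{eq:boundary}, $\sig(Z_v)$ differs from segment $v$ of $z^{(i)}$ by at most $36\epsilon B^6+4B\epsilon\leq40\epsilon B^6$ in each entry.

\emph{Pieces.} Let $\sigma_i$ be the supremum of $\|Y_v\|_1$ on level $i$. Let $\eta_i$ be the supremum of the entrywise differences between $\sig(Y_v)$ and segment $v$ of $\sum_{i'\geq i}z^{(i')}$. Put $\sigma_I=\eta_I=0$. The initial zero pieces of level $i$ are exact, since the higher levels contribute nothing before position $N_{i+1}$. All other pieces come from step~5. Lemma~\ref{lem:accuracy}(a) gives $\sigma_i\leq17B^5+\Lambda\sigma_{i+1}+4B\epsilon$, and so $\sigma_i\leq18B^5(2\Lambda)^I\leq18B^6$. Lemma~\ref{lem:accuracy}(c) now gives
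\[
\eta_i\leq40\epsilon B^6+\eta_{i+1}+2\epsilon\sigma_{i+1}+4B\epsilon\leq\eta_{i+1}+80\epsilon B^6 .
\]
Since $I\leq B$, we get $\eta_0\leq80\epsilon B^7=80/B<1/2$. Thus step~5 returns $z_t$.

All the entries in the statement are bounded by $B^{O(1)}$, and their real and imaginary parts are multiples of $\epsilon^2$. So they have $O(b)$ bits.
\end{proof}

\subsection{Layers}
We now arrange the state in layers. Level $i$ owns the layers $L_{i\kappa+c}$ with $0\leq c<\log k_i$, so each of the $J$ layers has exactly one owner. In round $v$ the level may use $L_{i\kappa+c}$ exactly when $2^c$ divides $v$, because $t=v2^{i\kappa}$. The subroutine does not need to know $t$. The number of layers that it receives determines both the active levels and the moves below.

\paragraph{Channels}
The layer $L_{i\kappa+c}$ lists layer $c$ of every channel of level $i$, in a fixed order. Update $v$ of a channel needs its layers $c$ with $2^c\mid v$, and these are precisely the available ones. To call the channels one after another we must regroup these lists by channel. We interleave the list for $c=0$ with the list for $c=1$, the result with the list for $c=2$, and so on. The bounds on the lengths of the lists double each time, so the total time is linear in the bound for the last list. After the calls we undo the interleaving in the same way.

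\paragraph{Buffers}
We store both buffers as a binary counter. After round $v$, the layer $L_{i\kappa+c}$ holds $2^c$ pairs of spectra if bit $c$ of $v$ is $1$, and $2^c$ pieces if it is $0$. Higher layers hold older spectra and later pieces. The initial state has this form with $v=0$.

Let $2^c$ be the largest power of two dividing $v$. If $c<\kappa$, round $v$ moves the new pair of spectra and the $2^c-1$ pairs in the lower layers of the level into $L_{i\kappa+c}$. It uses the first of the $2^c$ pieces that were in $L_{i\kappa+c}$, and distributes the other $2^c-1$ over the lower layers. If $c\geq\kappa$, then level $i+1$ is active. It takes all the spectra and supplies $k$ pieces. We use the first of these and distribute the other $k-1$ over the $\kappa$ layers. In both cases only available layers are touched, and a constant number of scans suffices.

\paragraph{Remaining Data}
The layer $L_{i\kappa}$ also holds the vector $P_v$, the values $b$, $J$, and $\kappa$, and a copy of the primes and the inverses for (F3). For $i>0$ it holds the table of Lemma~\ref{lem:mergetime} for merging segments of length $N_{i-1}$. Altogether this is $O(N_ib)$ bits.

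\subsection{Width and Cost}
Let $W(b)$ and $T(b)$ bound the width and the cost for all $K\leq2^b$. The constants hidden below do not depend on $b$ or on the depth of the recursion. The layer $L_{i\kappa+c}$ holds $16N_iR$ strings of length at most $W(\kappa)2^c$, and $O(2^cN_ib)$ further symbols. Since $2^cN_i=2^{i\kappa+c}$, we may take
\begin{equation}\label{eq:width}
W(b)=16R\,W(\kappa)+O(b).
\end{equation}

Now consider one period. Level $i$ performs $K/N_i$ rounds, and these form a whole number of periods of each of its channels. So its channels use at most $16N_iR\cdot T(\kappa)K/N_i=16R\,T(\kappa)K$ time.

In one round, the merges and the split take $O(kN_{i-1}p\kappa)=O(N_ib\kappa)$ time by Lemma~\ref{lem:mergetime}. For each frequency, the conversions in step~2 take $O(b\log^2b)$ time by (F3), and reducing the $O(\kappa)$-bit answers by long division takes $O(R\kappa^2)$ time. Both bounds are $O(b\kappa)$. The remaining arithmetic consists of additions, shifts, and changes of sign. Outside its channels, a level therefore spends $O(Kb\kappa)$ time per period on arithmetic.

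It remains to count the movement of data. The upward pass pushes the layers and the vector $Z_v$ of each level onto a stack, and the downward pass pops them. Together with the regrouping and the buffer operations, this takes $O(W(b)2^{\nu(t)})$ time in update $t$. By~\eqref{eq:ruler} the total over the period is $O(W(b)bK)$. Hence we may take
\begin{equation}\label{eq:cost}
T(b)=I\big(16R\,T(\kappa)+O(b\kappa)\big)+O(b\,W(b)).
\end{equation}

Put $\Delta(b)=\max\{1,\,W(b)/b,\,T(b)/b^2\}$. Both $I$ and $R$ are $O(b/\kappa)$, so~\eqref{eq:width} and~\eqref{eq:cost} give
\[
\Delta(b)\leq C\cdot\Delta(\lceil\log^3b\rceil)
\]
for an absolute constant $C$. For large $b$, two applications of $b\mapsto\lceil\log^3b\rceil$ give a value below $\log b$. The recursion thus has depth $O(\log^*b)$, and $\Delta(b)=2^{O(\log^*b)}$.

Finally we construct the initial state. The primes, the inverses, and the tables take $2^{O(\kappa)}$ time. Since $k_i$ takes at most two values, the whole recursion involves only $2^{O(\log^*b)}$ different kinds of channels. Each kind has an initial state of size $2^{O(\kappa)}$, which we build once, from the bottom of the recursion up, in $2^{O(\kappa)}$ time. The layers are then written by copying, in $O(W(b)K)$ time. The next theorem summarizes the section.

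\begin{theorem}\label{thm:band}
A single Turing machine subroutine gives, for all $b\geq2$ and all powers of two $2\leq K\leq2^b$, a layered solution to the $(K,b)$-band product problem with width $W=b\cdot2^{O(\log^*b)}$ and cost $b^2\cdot2^{O(\log^*b)}$. Its initial state can be written in $O(WK)+2^{O(\log^3b)}$ time.
\end{theorem}

\section{Obtaining an On-Line Multiplier}\label{sec:mult}
The band product handles whole digits, and it omits the pairs that involve digit $0$. We now add these pairs bit by bit, which also lets us answer while a digit is still incomplete.

Suppose first that the length $n\geq4$ is a known power of two. Let $b=\log n$, and let $K$ be the least power of two with $K\geq n/b$, so that $2\leq K\leq2^b$ and $K<2n/b$. Let $f_s$ and $g_s$ be the digits in base $2^b$ of the $n$-bit numbers $x$ and $y$. They vanish for $s\geq K$. For each bit position $t$ define
\[
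w_t=x_t\cdot\big(y\bmod2^{\min(t+1,b)}\big)+y_t\cdot\big(x\bmod2^{\min(t,b)}\big).
\]
Then $w_t2^t$ is the sum of the terms $x_sy_{s'}2^{s+s'}$ with $\max(s,s')=t$ and $\min(s,s')<b$. The terms with $\min(s,s')\geq b$ are exactly those counted by the band product. Hence
\begin{equation}\label{eq:product}
xy=\sum_tw_t2^t+\sum_{v\geq1}z_v2^{bv}.
\end{equation}

The machine keeps the lowest $b$ bits of both factors, the two current digits, and an accumulator that starts at $0$. When the pair $(x_t,y_t)$ arrives, it does the following.
\begin{enumerate}
\item If $t=bv$ for an integer $v\geq1$, it performs update $v$ on the completed digits $f_{v-1}$ and $g_{v-1}$, and adds $z_v$ to the accumulator.
\item It adds $w_t$ to the accumulator, writes the lowest bit of the accumulator, and shifts that bit out.
\end{enumerate}
Every term of~\eqref{eq:product} that has not yet been added is a multiple of $2^{t+1}$, so the output is correct. The accumulator has $O(b)$ bits, and apart from the updates the machine spends $O(b)$ time per bit.

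We keep the layers on a stack with $L_0$ on top. Update $v$ pops the layers that it needs and pushes them back afterwards, in $O(W2^{\nu(v)})$ time. There are fewer than $K$ updates. By Theorem~\ref{thm:band} and~\eqref{eq:ruler}, the total time including initialization is
\[
O(nb)+Kb^2\cdot2^{O(\log^*b)}+2^{O(\log^3b)}=n\log n\cdot2^{O(\log^*n)}.
\]

When the length is unknown, the machine saves its input on a work tape and starts with $n=4$. Whenever more than $n$ pairs have arrived, it doubles $n$, starts again on the saved input, and suppresses the bits that it has already written. The time bounds grow at least geometrically, so the last run dominates their sum. This completes the proof of Theorem~\ref{thm:main}.

\section{The Algebraic Model}\label{sec:algebraic}
Here we prove Theorem~\ref{thm:algebraic}. The lower bound says that every scale of the hierarchy needs its own multiplications. It sums over dyadic intervals, as the overlap arguments of~\cite{CA1969,PFM1974} do, but it counts linear forms rather than accesses to memory.

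\paragraph{Lower Bound}
For a polynomial $P$, let $P_d$ be its homogeneous part of degree $d$. We have $(PQ)_2=P_0Q_2+P_2Q_0+P_1Q_1$. By induction over the program, the quadratic part of any value computed by the end of stage $t$ is a linear combination of the products $P_1Q_1$ that belong to the nonscalar multiplications $PQ$ of stages $0,\ldots,t$. Write $P_1=\varphi(f)+\psi'(g)$ and $Q_1=\varphi'(f)+\psi(g)$ with linear forms $\varphi,\varphi',\psi,\psi'$. The part of $P_1Q_1$ that is bilinear in $f$ and $g$ is $\varphi(f)\psi(g)+\varphi'(f)\psi'(g)$. So each nonscalar multiplication supplies two \emph{terms} of the form $\varphi(f)\psi(g)$, and $h_t$ is a linear combination of the terms from stages $0,\ldots,t$.

For an interval $A$ of stages, let $V(A)$ be the span of the forms $\psi$ in the terms of those stages. A term from a stage before $a$ does not involve $f_a$. For $a\leq t$ the coefficient of $f_a$ in $h_t$ is $g_{t-a}$, so $g_{t-a}\in V([a,t])$. Consequently $V(A)$ contains $g_0,\ldots,g_{|A|-1}$ for every interval $A$.

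If $A_1$ and $A_2$ are the two halves of $A$, then $V(A)=V(A_1)+V(A_2)$, and both summands contain $g_0,\ldots,g_{|A|/2-1}$. Therefore
\[
\dim V(A)\leq\dim V(A_1)+\dim V(A_2)-|A|/2 .
\]
Summing over all dyadic intervals of length at least $2$ gives
\[
0\leq\dim V([0,n-1])\leq\sum_{t<n}\dim V(\{t\})-\frac n2\log n .
\]
The sum on the right is at most twice the number of nonscalar multiplications, which proves (a).

\paragraph{Upper Bound}
Approximate merging is not available in exact arithmetic. We use van der Hoeven's recursion~\cite{vdH2007} instead, with parameters suited to the faster transform. Let $U(J)$ bound the average number of operations per update, over a period, for complex band products with $K\leq2^J$. For $J$ above a constant, set $\kappa=\lceil J^\alpha\rceil<J$ and use the levels of Section~\ref{sec:band} with $k=2^\kappa$.

Each level computes the exact spectra of its segments directly from the input. It obtains $E_v$ from $4N_i$ recursive band products, one for each frequency. It then evaluates the signal of~\eqref{eq:boundary} by one more transform. Adding the results of all levels gives $z$. Thus
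\[
U(J)\leq\lceil J/\kappa\rceil\big(4U(\kappa)+O(J^\alpha)\big),\qquad\text{and so}\qquad\frac{U(J)}J\leq8\,\frac{U(\kappa)}\kappa+O(1).
\]
The recursion has depth $O(\log\log J)$, which gives $U(J)=O(J\log^cJ)$. With $K=n$ we have $h_0=f_0g_0$ and $h_t=z_t+f_0g_t+f_tg_0$ for $0<t<n$. This proves (b).

\section{Conclusion and Future Work}
We have shown that a multitape Turing machine can multiply on-line in $n\log n\cdot2^{O(\log^*n)}$ steps, against a lower bound of $\Omega(n\log n)$. For power series over infinite fields, we have shown that the on-line restriction raises the number of nonscalar multiplications by a factor of exactly $\Theta(\log n)$.

The main question left open is whether $O(n\log n)$ steps suffice. Our remaining factor comes from the oversampling and the extra precision, each of which enlarges the data by a constant in every round of the recursion. A second question is whether spectra can be merged cheaply without approximation. This could extend Theorem~\ref{thm:main} to polynomials over small finite fields and improve Theorem~\ref{thm:algebraic}(b).

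\end{document}
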